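# Finding and Counting Patterns in Minor-Free Graphs in Time $2^{O(\sqrt k)}$ and Polynomial Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Problems that ask for a $k$-vertex pattern in a planar or minor-free graph can often be solved in time subexponential in $k$. For problems outside the scope of bidimensionality, such as Directed $k$-Path, this was achieved by Fomin et al., by Nederlof, and by Marx, Pilipczuk and Pilipczuk. Their algorithms run in time $2^{\sqrt k\,\mathrm{polylog}\,k}\,n^{O(1)}$ and use exponential space.

We remove both the logarithmic factors and the exponential space. On every proper minor-closed class, we count the directed paths, cycles and trees, the matchings, and the independent sets of size $k$ deterministically in time $2^{O(\sqrt k)}n^{O(1)}$ and polynomial space. We also solve Subgraph Isomorphism on these classes in time $2^{O(k/\log k)}n^{O(1)}$ and polynomial space. The previous polynomial-space bound was $2^{O(k\log k)}n^{O(1)}$.

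## 1 Introduction

Many parameterized problems that take time $2^{O(k)}n^{O(1)}$ on general graphs can be solved in time $2^{O(\sqrt k)}n^{O(1)}$ on graphs that exclude a fixed minor. The classical explanation is bidimensionality [8]: either the treewidth is $O(\sqrt k)$, or a large grid minor decides the instance. This argument fails once the input has directions or weights, or when solutions have to be counted.

**Small patterns.** Dorn et al. [11] asked whether Directed $k$-Path has a subexponential parameterized algorithm on planar graphs; see also Tazari [24]. Fomin et al. [12] gave a randomized $2^{O(\sqrt k\log^2k)}n^{O(1)}$-time algorithm for this problem, and for other connected patterns, on apex-minor-free graphs. Nederlof [19] showed how to count patterns in planar graphs. His running time is $2^{\sqrt k\,\mathrm{polylog}\,k}n^{O(1)}$ for paths, matchings and independent sets, and $2^{O(k/\log k)}n^{O(1)}$ in general. Recently, Marx, Pilipczuk and Pilipczuk [17] obtained randomized $2^{\sqrt k\,\mathrm{polylog}\,k}n^{O(1)}$-time algorithms on all proper minor-closed classes. All these algorithms are dynamic programs with tables of exponential size.

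**Polynomial space.** Much less is known when the space must be polynomial. Evaluating a dynamic program of width $w$ by divide and conquer takes time $2^{O(w\log n)}$. For $w=\sqrt k$ and $n=2^{\sqrt k}$, this is no longer subexponential in $k$.

For *undirected* $k$-Path, Lokshtanov, Mnich and Saurabh [15] achieved time $2^{O(\sqrt k\log^2k)}n^{O(1)}$ in polynomial space. Nederlof et al. [20] improved the exponent to $O(\sqrt k\log k)$ using randomization. Both results rest on bidimensionality. For Directed $k$-Path and for the counting problems above, we know of no earlier polynomial-space algorithm with running time $2^{k^{1-\varepsilon}}n^{O(1)}$, even on planar graphs. For Subgraph Isomorphism on minor-free graphs, the best polynomial-space bound is $2^{O(k\log k)}n^{O(1)}$, due to Pilipczuk and Siebertz [22].

**Our contribution.** We show that neither the logarithms nor the exponential space are needed. A digraph is called $K_h$-minor-free if its underlying graph is.

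**Theorem 1.1.** *Fix $h$. Suppose we are given a $K_h$-minor-free graph or digraph on $n$ vertices, nonnegative integer weights bounded by $n^{O(1)}$ on its vertices and edges, and a number $k$. For each total weight, the following objects can be counted deterministically in time $2^{O(\sqrt k)}n^{O(1)}$ and polynomial space:*

1. *directed or undirected paths and cycles on $k$ vertices;*
2. *out-trees or undirected trees on $k$ vertices;*
3. *matchings with $k$ edges, independent sets of size $k$, and induced subgraphs on $k$ vertices.*

In particular, this solves Directed $k$-Path, Densest $k$-Subgraph, and Steiner Tree parameterized by the number of vertices in the solution. The theorem improves the running times cited above even if space is ignored.

The exponent $1/2$ is a natural limit. By the standard quadratic reduction, solving planar Independent Set in time $2^{k^{1/2-\varepsilon}}n^{O(1)}$ would solve 3-SAT formulas of length $L$ in time $2^{O(L^{1-2\varepsilon})}$. The recently announced subexponential algorithms for 3-SAT do not achieve this [18].

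**Theorem 1.2.** *Fix $h$. Given a $K_h$-minor-free graph $G$ on $n$ vertices and any graph $H$ on $k$ vertices, one can decide whether $G$ has a subgraph isomorphic to $H$ deterministically in time $2^{O(k/\log k)}n^{O(1)}$ and polynomial space.*

**Our techniques.** Both results rest on a decomposition theorem. A *labelled tree decomposition* is a tree decomposition with bags $\beta(t)$ together with a function $\lambda\colon V(G)\to\mathbb N$. Think of $\lambda(v)$ as the number of bits paid for naming $v$. In analogy with Kraft's inequality, we define the *Kraft width* as
$$\max_t\ \sum_{v\in\beta(t)}2^{-\lambda(v)}.$$

**Theorem 1.3.** *Fix $h$. Given a $K_h$-minor-free graph $G=(V,E)$, an integer $a\ge1$ and weights $x\colon V\to\mathbb Q_{\ge0}$, one can compute in polynomial time a labelled tree decomposition of Kraft width $O(a)$, with labels at most $\log|V|$, such that*
$$\sum_{v\in V}x(v)\lambda(v)\le\frac1a\sum_{v\in V}x(v).$$

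Deleting the vertices with positive labels leaves treewidth $O(a)$. So the theorem refines the weighted form of the low-treewidth partitions of DeVos et al. [9]. As in [17], the bags may be large while the pattern meets them sparsely. The labels additionally make these intersections cheap to describe. For $a\approx\sqrt k$, a typical $k$-set has total label $O(\sqrt k)$, and a bag has only $2^{O(\sqrt k)}$ subsets that cheap.

To save space, we use each decomposition for a single cut. We guess a central bag and the intersection of the pattern with it, and then decompose each remaining part afresh for the smaller parameter. The costs of the levels form a geometric series. Once the parameter is so small that dynamic programming fits in polynomial space, we switch to it.

Several ingredients are standard. Combining divide and conquer with small dynamic programs appears in [13, 15], and saving space by evaluating at points in [16]. Connectivity is handled with determinants and anticommuting variables, as in [6, 25]. The cancellation of cycles between two kinds of variables goes back to [21].

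**Organization of the paper.** Section 2 fixes notation. Section 3 reduces Theorem 1.1 to the evaluation of one kind of sum, and Section 4 gives the recursion that evaluates it. Section 5 constructs the decompositions and proves Theorem 1.3. Section 6 treats Subgraph Isomorphism, and Section 7 lists open questions.

## 2 Preliminaries

**Notation.** We fix $h\ge3$ and a $K_h$-minor-free graph $G=(V,E)$ with $n\ge2$ vertices, and assume $k\le n$. Constants in $O(\cdot)$ may depend on $h$ and on the constants $q,r$ introduced below. The notation $O^\star(\cdot)$ hides factors polynomial in the input size. Logarithms are binary. For a function $c$ on vertices we write $c(S)=\sum_{v\in S}c(v)$. By $N(S)$ we denote the set of neighbours of $S$ outside $S$.

**Tree decompositions.** Our decompositions are rooted and have $O(n)$ nodes, each with at most two children. For a node $t$ we use the following notation:

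- $V_t$ is the union of the bags in the subtree of $t$;
- $A_t$ is the intersection of $\beta(t)$ with the bag of the parent, and is empty at the root;
- $I_t=V_t\setminus A_t$;
- $O_t$ is the set of vertices outside $V_t$.

We denote the children of $t$ by $t_1,t_2$, and set $I_{t_i}=\emptyset$ for a missing child. The sets $I_{t_1},I_{t_2},O_t,\beta(t)$ partition the vertex set, and no edge joins two of the first three. Moreover, $I_t$ is the disjoint union of $I_{t_1}$, $I_{t_2}$ and $\beta(t)\setminus A_t$.

Let $\omega$ be a nonnegative function on the vertices with total $\Omega>0$. The nodes with $\omega(I_t)>\Omega/2$ form a path starting at the root. Hence exactly one node $t$ satisfies
$$\omega(I_{t_1}),\ \omega(I_{t_2})\ \le\ \Omega/2\ <\ \omega(I_t). \tag{1}$$
We call it the *centre* of $\omega$. It also satisfies $\omega(O_t)<\Omega/2$.

**Anticommuting variables.** Let $r$ be an even constant. Every vertex $v$ has a set $\Theta_v=\{\theta_{v,1},\dots,\theta_{v,r}\}$ of *generators*, and $\Theta_P=\bigcup_{v\in P}\Theta_v$. We work in the exterior algebra over $\mathbb Z$, so generators anticommute and square to zero. An element is *even* if all its monomials have even degree. Even elements commute with everything.

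Order the generators so that each $\Theta_v$ is consecutive. For a set $\Xi$ of generators, let $\overline\Xi$ be their ordered product, and let $[\Xi]F$ be the coefficient of $\overline\Xi$ in $F$. Then
$$[\Xi](F_1\cdots F_p)=\sum_{\Xi=\Xi_1\sqcup\dots\sqcup\Xi_p}\operatorname{sgn}(\Xi_1,\dots,\Xi_p)\prod_{i=1}^p[\Xi_i]F_i, \tag{2}$$
where the sign is defined by $\overline{\Xi_1}\cdots\overline{\Xi_p}=\operatorname{sgn}(\Xi_1,\dots,\Xi_p)\,\overline\Xi$. Since $r$ is even, adding a whole block $\Theta_v$ to one part does not change the sign.

We write $\int_PF$ for the element, free of generators from $\Theta_P$, that multiplies $\overline{\Theta_P}$ in $F$. We also use the following standard identity for a matrix $M$ indexed by a vertex set $Q$:
$$\prod_{v\in Q}\Big(\theta_{v,1}\sum_{u\in Q}M_{vu}\theta_{u,2}\Big)=\det(M)\prod_{v\in Q}\theta_{v,1}\theta_{v,2}. \tag{3}$$

**Separators with costs.** We use the excluded minor mainly through the following lemma. Its planar case is due to Djidjev [10]. The general case follows by adapting the argument of Alon, Seymour and Thomas [1]. We do not claim it as new, but we include a proof in Appendix A.

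**Lemma 2.1.** *Let $c\colon V\to\mathbb Q_{>0}$, $w\colon V\to\mathbb Q_{\ge0}$ and $\rho\in\mathbb Q_{>0}$ satisfy $\sum_v c(v)^2\le\rho^2$. In polynomial time one can find $S\subseteq V$ with $c(S)\le h^2\rho$ such that every component of $G-S$ has $w$-weight at most $w(V)/2$.*

## 3 From patterns to pattern sums

All the problems in Theorem 1.1 are instances of one problem.

**Definition 3.1.** Fix constants $q$ and $r$, and call the elements of $[q]$ *spins*. Suppose we are given

- for each vertex $v$ and spin $\sigma$, an even element $f_v(\sigma)$ in the generators $\Theta_v$; and
- for each edge $uv$ and spins $\sigma$ at $u$ and $\sigma'$ at $v$, an even element $g_{uv}(\sigma,\sigma')$ in the generators $\Theta_u\cup\Theta_v$.

For $P\subseteq V$ and $\sigma\colon P\to[q]$, put
$$F(P,\sigma)=\prod_{v\in P}f_v(\sigma_v)\prod_{uv\in E(G[P])}g_{uv}(\sigma_u,\sigma_v).$$
The *pattern sum* is the integer
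$$Z_k=\sum_{P\subseteq V,\ |P|=k}\ \sum_{\sigma\colon P\to[q]}[\Theta_P]\,F(P,\sigma).$$

**Theorem 3.2.** *The pattern sum $Z_k$ can be computed deterministically in time $O^\star(2^{O(\sqrt k)})$ and polynomial space.*

*Proof of Theorem 1.1 assuming Theorem 3.2.* Let $w$ denote the weights. Let $y$ be a power of two with polynomially many bits that exceeds the number of subgraphs of the input. Put $A_{uv}=y^{w(uv)}$ if $(u,v)$ is an arc, and $A_{uv}=0$ otherwise. An undirected edge counts as two opposite arcs.

In each construction below, we also multiply $f_v$ by $y^{w(v)}$. The pattern sum will then equal the sum of $y^{\text{weight}}$ over the objects counted. Its base-$y$ digits are the required numbers. Any factor that is not specified equals $1$.

*Paths and cycles.* We count the paths on $k\ge2$ vertices from $s$ to $s'\ne s$. Take $q=2$ and $r=4$, and write $o_v=\theta_{v,1}\theta_{v,2}$ and $\iota_v=\theta_{v,3}\theta_{v,4}$. Put
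$$g_{uv}(1,1)=(1+A_{uv}\,o_u\iota_v)(1+A_{vu}\,o_v\iota_u),$$
$$g_{uv}(2,2)=(1+A_{uv}\,\theta_{u,1}\theta_{v,2})(1+A_{vu}\,\theta_{v,1}\theta_{u,2}).$$
Let $f_s(1)=\iota_s$, $f_{s'}(1)=o_{s'}$ and $f_s(2)=f_{s'}(2)=0$. For every other vertex $v$, let $f_v(2)=-\iota_v$.

A term of $[\Theta_P]F(P,\sigma)$ selects arcs whose ends have equal spins. Every vertex of $P$ gets exactly one entering and one leaving arc, except that no arc enters $s$ and no arc leaves $s'$. So the selected arcs form disjoint cycles and, if $P$ meets $\{s,s'\}$, one path from $s$ to $s'$ with spin $1$.

Arcs of spin $1$ contribute no sign. By (3), the set $Q$ of vertices with spin $2$ contributes $(-1)^{|Q|}$ times the sign of a permutation of $Q$. This equals $-1$ for each cycle of spin $2$. Summing over the spins, every cycle contributes a factor $1-1=0$. Only the paths on $k$ vertices survive.

To count all paths, sum over $s$ and $s'$. To count cycles, sum over the arcs $(s',s)$, multiplying by $A_{s's}$, and divide by $k$. For undirected paths, and for undirected cycles with $k\ge3$, divide by $2$ in addition.

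*Trees.* We count the out-trees with root $s$. Take $q=1$, $r=2$ and $f_s=\theta_{s,1}\theta_{s,2}$. Every arc $(u,v)$ contributes to $g_{uv}$ the factor
$$1+A_{uv}\,\theta_{v,1}(\theta_{v,2}-\theta_{u,2}).$$
A nonzero term chooses a parent $p(v)\in P$ for each $v\in P\setminus\{s\}$. By (3), its coefficient is the determinant with rows $e_v-e_{p(v)}$, together with the row $e_s$ if $s\in P$.

If the chosen arcs contain a cycle, the rows of that cycle sum to zero. Otherwise $s\in P$, the arcs form an out-tree rooted at $s$, and the matrix is unitriangular in a suitable order. Now sum over $s$, and divide by $k$ in the undirected case.

*The remaining objects.* Take $q=1$. For matchings, use $Z_{2k}$ with $r=2$ and $g_{uv}=1+y^{w(uv)}\,\overline{\Theta_u}\,\overline{\Theta_v}$. For independent sets, use $r=0$ and $g_{uv}=0$. For induced subgraphs, use $r=0$ and let $g_{uv}$ be $y$ raised to the total weight of the edges between $u$ and $v$. ∎

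It remains to prove Theorem 3.2.

## 4 The recursion

The following lemma, proved in Section 5, is all that the algorithm needs to know about $G$. Part (b) ensures that each pattern is counted in exactly one decomposition.

**Lemma 4.1.** *Let $R\subseteq V$, let $1\le\ell\le|R|$, and put $a=\lceil\sqrt\ell\,\rceil$. In polynomial time one can compute labelled tree decompositions $(\mathcal T_j,\lambda_j)_{j\in[J]}$ of $G[R]$ with the following properties. Call a set $T$* $j$-light *if $\lambda_j(T)\le3a$.*

*(a) Every bag of $\mathcal T_j$ has $2^{O(\sqrt\ell)}$ subsets that are $j$-light.*

*(b) Every $\ell$-set $P\subseteq R$ can be assigned an index $j(P)$ such that $P$ is $j(P)$-light and, for all $j\in[J]$,*
$$\mathbf 1[\,j(P)=j\,]=\sum_{i=1}^{M}\alpha_{j,i}\prod_{v\in P}z_{j,i}(v).$$
*Here $M=2^{O(\sqrt\ell)}n^{O(1)}$. The $z_{j,i}(v)$ are integers, and the $\alpha_{j,i}$ are rationals with a common denominator of polynomial length. Each of these numbers can be computed in polynomial time.*

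Subsets of light sets are light. Hence the light subsets of a bag can be listed with polynomial delay in polynomial space, and by (a) each has size $O(\sqrt\ell)$. We fix a constant $b\ge1$ such that $r|T|\le b\sqrt\ell$ for every light subset $T$ of a bag.

**Subproblems.** A subproblem is a tuple $(R,\ell,\Xi,f)$, where

- $R\subseteq V$ and $\ell\ge0$;
- $\Xi$ is a set of generators belonging to vertices outside $R$;
- for $v\in R$, the element $f_v(\sigma)$ is given as a product of polynomially many even elements. Each of them involves $O(1)$ generators, all of which belong to $v$ or to vertices outside $R$.

The edge factors $g_{uv}$ never change. The value of the subproblem is
$$\operatorname{val}(R,\ell,\Xi,f)=\sum_{P\subseteq R,\ |P|=\ell}\ \sum_{\sigma\colon P\to[q]}[\Xi\cup\Theta_P]\,F(P,\sigma).$$
Thus $Z_k=\operatorname{val}(V,k,\emptyset,f)$. Informally, $\Xi$ records what the previously guessed vertices still expect from $R$. If $\ell=0$, the value is $\mathbf 1[\Xi=\emptyset]$, and if $\ell>|R|$, it is $0$. We call these subproblems *trivial*. The *measure* of a subproblem is
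$$\mu=|\Xi|+8b\sqrt\ell.$$

**Lemma 4.2.** *The value of a subproblem with $\mu\le\log n$ can be computed in polynomial time.*

**Lemma 4.3.** *The value of a nontrivial subproblem is a sum of $2^{O(\mu)}n^{O(1)}$ terms. Each term is a rational coefficient times the values of three subproblems of measure at most $\frac{11}{12}\mu$. The terms can be listed in time $O^\star(2^{O(\mu)})$ and polynomial space.*

*Proof of Theorem 3.2 assuming Lemmas 4.2 and 4.3.* Apply Lemma 4.3 recursively, and stop at subproblems that are trivial or have $\mu\le\log n$. When $\mu>\log n$, we have $n^{O(1)}\le2^{O(\mu)}$, so a call makes $2^{O(\mu)}$ recursive calls. The measure starts at $8b\sqrt k$ and decreases geometrically. Hence there are $2^{O(\sqrt k)}$ calls in total, and each takes time $O^\star(2^{O(\sqrt k)})$.

The recursion has depth $O(1+\log k)$. In the proof of Lemma 4.3, one level extends each product $f_v(\sigma)$ by some edge factors and one integer of polynomial length. The values of subproblems are therefore integers of polynomial length. The partial sums within one call have the common denominator from Lemma 4.1. So the space is polynomial. ∎

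We need one auxiliary fact.

**Lemma 4.4.** *Given even elements $F_1,\dots,F_L$, each involving $O(1)$ generators, and a set $\Xi$ of $m$ generators, one can compute $[\Xi](F_1\cdots F_L)$ in time $O^\star(2^{O(m)})$ and polynomial space.*

*Proof.* Set all generators outside $\Xi$ to zero. Assume $L\ge2$, and keep $L$ fixed throughout the recursion. If $m\le\log L$, multiply the elements out.

Otherwise, for each partition in (2), there is a unique $i$ such that the first $i-1$ parts contain at most $m/2$ generators and the first $i$ parts contain more. So the coefficient is a signed sum of the products
$$[\Xi'](F_1\cdots F_{i-1})\cdot[\Xi'']F_i\cdot[\Xi'''](F_{i+1}\cdots F_L).$$
The sum runs over all $i$ and all partitions $\Xi=\Xi'\sqcup\Xi''\sqcup\Xi'''$ with $|\Xi'|\le m/2<|\Xi'|+|\Xi''|$. This makes at most $2L\cdot3^m\le2\cdot6^m$ recursive calls, each with at most $m/2$ generators. ∎

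*Proof of Lemma 4.3.* Put $m=|\Xi|$. Write $f_v=\sum_df_v^{(d)}$, where $f_v^{(d)}$ collects the monomials with exactly $d$ generators from $\Xi$.

A *configuration* is a triple $(P,\sigma,\delta)$, where $P$ is an $\ell$-subset of $R$, $\sigma\colon P\to[q]$, and $\delta\colon P\to\mathbb N$ satisfies $\delta(P)=m$. Its value is $[\Xi\cup\Theta_P]F(P,\sigma)$ with each $f_v$ replaced by $f_v^{(\delta(v))}$. The edge factors inside $R$ contain no generator from $\Xi$. Hence $\operatorname{val}$ is the sum of the values of all configurations.

The *load* $\omega$ of a configuration is zero outside $P$. On $P$ it is defined in one of two ways.

- If $m>4b\sqrt\ell$, then $\omega=\delta$, with total $\Omega=m$.
- Otherwise $\omega\equiv1$ on $P$, with total $\Omega=\ell$.

*Choosing the decomposition.* Apply Lemma 4.1. Let $Z_j(f)$ be the total value of the configurations for which $P\cap\beta(t)$ is $j$-light, where $t$ is the centre of $\omega$ in $\mathcal T_j$. Let $z_{j,i}f$ denote the family of factors $z_{j,i}(v)f_v(\sigma)$. Then
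$$\operatorname{val}(R,\ell,\Xi,f)=\sum_{j=1}^J\sum_{i=1}^M\alpha_{j,i}\,Z_j(z_{j,i}f). \tag{4}$$
Indeed, the set of configurations included in $Z_j$ does not depend on $i$. By Lemma 4.1(b), the inner sum multiplies the value of an included configuration by $\mathbf 1[j(P)=j]$. Every configuration is included for $j=j(P)$, because $P$ itself is then light. So each is counted exactly once.

*Cutting at the centre.* We now expand $Z_j(f)$. Fix a node $t$, a light set $T\subseteq\beta(t)$, and spins on $T$. Put $R_1=I_{t_1}$, $R_2=I_{t_2}$ and $R_3=O_t$. Fix numbers $\ell_1,\ell_2,\ell_3$ with sum $\ell-|T|$. For $v\in R_1\cup R_2\cup R_3$, define
$$f'_v(\sigma)=f_v(\sigma)\prod_{u\in T,\ uv\in E}g_{uv}(\sigma_u,\sigma).$$

Consider $P=T\cup P_1\cup P_2\cup P_3$ with $P_i\subseteq R_i$ and $|P_i|=\ell_i$. No edge joins different sets $R_i$, so $F(P,\sigma)=F_1F_2F_3F_4F_5$, where

- for $i\le3$, $F_i$ is $F(P_i,\sigma)$ formed with $f'$ in place of $f$;
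- $F_4$ is the product of the vertex factors of $T\setminus A_t$;
- $F_5$ is the product of the vertex factors of $T\cap A_t$ and the edge factors inside $T$.

The generators $\Theta_{P_i}$ occur only in $F_i$. By (2), $[\Xi\cup\Theta_P]F(P,\sigma)$ is the sum, over all partitions $\Xi\cup\Theta_T=\Xi_1\sqcup\dots\sqcup\Xi_5$, of
$$\operatorname{sgn}(\Xi_1,\dots,\Xi_5)\cdot[\Xi_4]F_4\cdot[\Xi_5]F_5\cdot\prod_{i=1}^3[\Xi_i\cup\Theta_{P_i}]F_i.$$

Such a term receives contributions only from those $\delta$ whose totals on $P_1$, $P_2$, $P_3$, $T\setminus A_t$ and $T\cap A_t$ equal $|\Xi\cap\Xi_1|,\dots,|\Xi\cap\Xi_5|$, respectively. So, for either definition of the load, the loads $\omega_1,\dots,\omega_5$ of these five sets are determined by $T$, the numbers $\ell_i$ and the partition. By (1), the node $t$ is the centre exactly when
$$\omega_1,\ \omega_2\ \le\ \Omega/2\ <\ \omega_1+\omega_2+\omega_4. \tag{5}$$

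Summing over the sets $P_i$ and their spins gives
$$Z_j(f)=\sum\operatorname{sgn}(\Xi_1,\dots,\Xi_5)\cdot[\Xi_4]F_4\cdot[\Xi_5]F_5\cdot\prod_{i=1}^3\operatorname{val}(R_i,\ell_i,\Xi_i,f'). \tag{6}$$
The sum runs over $t$, $T$, the spins on $T$, the numbers $\ell_i$, and the partitions that satisfy (5).

There are $2^{O(\sqrt\ell)}$ choices for $T$ and its spins, and at most $5^{m+b\sqrt\ell}$ partitions. Thus (4) and (6) together have $2^{O(\mu)}n^{O(1)}$ terms. Lemma 4.4 computes the coefficients $[\Xi_4]F_4$ and $[\Xi_5]F_5$.

*Progress.* By (5), each of $\omega_1,\omega_2,\omega_3$ is at most $\Omega/2$. Let $\mu_i$ be the measure of the $i$-th subproblem.

If $m>4b\sqrt\ell$, then $|\Xi_i|\le m/2+b\sqrt\ell\le3m/4$ and $\mu<3m$. So $\mu-\mu_i\ge m/4\ge\mu/12$.

Otherwise $\ell_i\le\ell/2$, $|\Xi_i|\le m+b\sqrt\ell$ and $\mu\le12b\sqrt\ell$. So
$$\mu-\mu_i\ \ge\ 8b\sqrt\ell\,\big(1-1/\sqrt2\big)-b\sqrt\ell\ \ge\ b\sqrt\ell\ \ge\ \mu/12.\qquad∎$$

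*Proof of Lemma 4.2.* Assume the subproblem is nontrivial, and set to zero all generators outside $\Xi\cup\Theta_R$. Let $Z'_j(f)$ be the part of $\operatorname{val}$ that comes from the sets $P$ whose intersection with *every* bag of $\mathcal T_j$ is $j$-light. Identity (4) holds with $Z'_j$ in place of $Z_j$, for the same reason. Since $\sqrt\ell\le\log n$, it has polynomially many terms. So it suffices to compute $Z'_j(f)$.

For a node $t$, a light set $T\subseteq A_t$, spins $\sigma$ on $T$, and $\ell'\le\ell$, define
$$Y_t(T,\sigma,\ell')=\sum_{P',\,\sigma'}\ \int_{P'}\ \prod_{v\in P'}f_v\prod_{\substack{e\in E(G[T\cup P'])\\ e\cap P'\ne\emptyset}}g_e.$$
Here $P'$ ranges over the $\ell'$-subsets of $I_t$ such that $T\cup P'$ has a light intersection with every bag in the subtree of $t$. The assignment $\sigma'$ ranges over the spins on $P'$, and all factors are evaluated at the chosen spins. This element lies in the algebra generated by $\Xi\cup\Theta_T$. For a missing child, put $Y=\mathbf 1[\ell'=0]$.

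Split $P'$ into $T'=P'\cap\beta(t)$ and its parts in $I_{t_1}$ and $I_{t_2}$. Writing $U=T\cup T'$, we obtain
$$Y_t(T,\sigma,\ell')=\sum\ \int_{T'}\ \prod_{v\in T'}f_v\prod_{\substack{e\in E(G[U])\\ e\cap T'\ne\emptyset}}g_e\ \prod_{i=1}^2Y_{t_i}(U\cap A_{t_i},\sigma,\ell_i).$$
The sum runs over the sets $T'\subseteq\beta(t)\setminus A_t$ with $U$ light, the extensions of $\sigma$ to $T'$, and $\ell_1+\ell_2=\ell'-|T'|$. No signs arise, because all factors and all products $\overline{\Theta_v}$ are even.

There are polynomially many entries, and each is a sum of polynomially many terms. Every product is computed in an algebra with at most $|\Xi|+b\sqrt\ell\le\log n$ generators, whose dimension is at most $n$. Finally, $Z'_j(f)=[\Xi]\,Y_{\mathrm{root}}(\emptyset,\emptyset,\ell)$. ∎

## 5 The decompositions

We first derive Lemma 4.1 from Theorem 1.3. The first step is the usual multiplicative weights argument [3].

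*Proof of Lemma 4.1 assuming Theorem 1.3.* Let $\Lambda=\lceil\log n\rceil$, and let $J=2^d$ be the power of two with $a\Lambda^2\le J<2a\Lambda^2$. Start with $x_1\equiv1$ on $R$. For $j=1,\dots,J$, apply Theorem 1.3 to $G[R]$, $a$ and $x_j$ to obtain $(\mathcal T_j,\lambda_j)$, and put
$$x_{j+1}(v)=x_j(v)\,\big(1+\lambda_j(v)/\Lambda\big).$$

Then $x_{j+1}(R)\le\big(1+\frac1{a\Lambda}\big)x_j(R)$. Since $1+u\ge2^u$ for $u\in[0,1]$, every vertex $v$ satisfies
$$2^{\sum_j\lambda_j(v)/\Lambda}\ \le\ x_{J+1}(v)\ \le\ n\,e^{J/(a\Lambda)}.$$
Hence $\sum_j\lambda_j(v)\le\Lambda^2+1.5J/a\le3J/a$. For every $\ell$-set $P$, the average of $\lambda_j(P)$ over $j$ is therefore at most $3\ell/a\le3a$.

*Part (a).* The number of $j$-light subsets of a bag $B$ is at most
$$\sum_{T\subseteq B}2^{3a-\lambda_j(T)}=2^{3a}\prod_{v\in B}\big(1+2^{-\lambda_j(v)}\big)\le2^{3a}e^{O(a)},$$
by the bound on the Kraft width.

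*Part (b).* Place the indices $j$ at the leaves of a complete binary tree of depth $d$. Given $P$, walk down from the root. At each node, move to the child whose leaves have the smaller sum of $\lambda_j(P)$, going left on a tie. Let $j(P)$ be the leaf reached. The average of $\lambda_j(P)$ over the remaining leaves never increases, so $P$ is $j(P)$-light.

For an inner node $\nu$, put
$$\Delta_\nu(v)=J\Lambda+\sum_{j\text{ below the left child}}\lambda_j(v)-\sum_{j\text{ below the right child}}\lambda_j(v).$$
This is an integer in $[0,2J\Lambda]$. The walk goes left at $\nu$ exactly when $\Delta_\nu(P)\le\ell J\Lambda$.

Let $D=2\ell J\Lambda$. Since Vandermonde matrices are invertible, every function on $\{0,\dots,D\}$ is a rational linear combination of the functions $e\mapsto z^e$ for $z=1,\dots,D+1$. Moreover,
$$z^{\Delta_\nu(P)}=\prod_{v\in P}z^{\Delta_\nu(v)}.$$
Express in this way the indicator of each of the $d$ decisions that lead to the leaf $j$, and multiply the expressions. This gives the required identity, with
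$$M=(D+1)^d=2^{O(\log^2(2\ell\Lambda))}\le2^{O(\sqrt\ell)}n^{O(1)}.$$
The $d$-th power of the Vandermonde determinant is a common denominator. Since $D$ is polynomial in $n$, all these numbers can be computed in polynomial time. ∎

We now prove Theorem 1.3 by splitting the graph recursively. A direct analysis would charge a vertex at every level of the recursion and lose a factor depending on $n$. To avoid this, we rank the vertices of each region by weight and charge only one block of ranks. We then choose the separator so that the charged vertices move up in the ranking.

*Proof of Theorem 1.3.* Put $\gamma=h^2$ and $p=5544\,\gamma a$. Fix a linear order of $V$ in which $x$ is nonincreasing.

For $R\subseteq V$, the *rank* of $v\in R$ is its position within $R$. For $i\ge0$, let $K_i(R)$ be the set of vertices of rank at most $8^ip^2$, and let
$$B_i(R)=K_{i+1}(R)\setminus K_i(R).$$
Thus $|B_i(R)|\le7\cdot8^ip^2$, with equality whenever $B_{i+1}(R)\ne\emptyset$.

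**The construction.** Each node has a nonempty *region* $R$ and a *boundary* $W=N(R)$. The root has $R=V$. The vertices of $W$ have already received their labels, and we maintain the invariant
$$\sum_{v\in W}2^{-\lambda(v)}\le18\gamma p. \tag{7}$$

Give tentative labels to the vertices of $R$: label $0$ on $K_0(R)$, and label $2i$ on $B_i(R)$. These labels are at most $\log|V|$. For $v\in R\cup W$, let $c(v)$ be $2^{-\text{label}}$. Since $c\le1$ and $p\ge18\gamma$, invariant (7) gives $\sum_{v\in W}c(v)^2\le p^2$. Therefore
$$\sum_{v\in R\cup W}c(v)^2\ \le\ p^2+p^2+\sum_{i\ge0}7\cdot8^ip^2\cdot16^{-i}\ =\ (4p)^2.$$

Choose an index $i^*$ that maximizes $(3/4)^i\,x(B_i(R))$, and call this maximum $\Phi$. Apply Lemma 2.1 twice to $G[R\cup W]$, with costs $c$ and $\rho=4p$.

1. With weight $c$ on $W$ and weight $0$ on $R$, obtain a separator $S_1$.
2. With weight $1$ on $K_{i^*}(R)$ and weight $0$ elsewhere, obtain a separator $S_2$.

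Let $S$ consist of $S_1$, $S_2$ and the first vertex of $R$. Then $c(S)\le8\gamma p+1\le9\gamma p$. The bag of the node is $W\cup S$, and the tentative labels on $S\cap R$ become final. Create one child for each component $R'$ of $G[R\setminus S]$, with region $R'$.

**Validity and width.** We have $N(R')\subseteq W\cup S$. The set $R'\cup(N(R')\setminus S)$ is connected and avoids $S_1$. Hence $c(N(R')\setminus S)\le c(W)/2$, and
$$c(N(R'))\le9\gamma p+9\gamma p.$$
This is (7) for the child. Every bag has cost at most $27\gamma p=O(a)$.

Each vertex is labelled at exactly one node. Apart from that node, it lies in the bags of those descendants whose regions are adjacent to it, and these nodes form a connected subtree. Both ends of an edge lie in the bag of the node that labels the later of them. So we obtain a tree decomposition.

Every node labels at least one vertex. Hence there are at most $|V|$ nodes and the construction takes polynomial time. Replacing nodes by binary trees of copies makes the decomposition binary.

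**The cost of one node.** Abbreviate $B_i=B_i(R)$. Positive labels are assigned only in the sets $S\cap B_{i+1}$ for $i\ge0$. Such a set has at most $9\gamma p\cdot4^{i+1}$ vertices, each with label $2(i+1)$. If it is nonempty, each of its vertices has weight at most the average weight on $B_i$, which is $x(B_i)/(7\cdot8^ip^2)$. Consequently,
$$\sum_{v\in S\cap R}x(v)\lambda(v)\ \le\ \frac{72\gamma}{7p}\sum_{i\ge0}(i+1)\,2^{-i}\,x(B_i)\ \le\ \frac{11\gamma}{p}\,\Phi\sum_{i\ge0}(i+1)\Big(\frac23\Big)^i\ =\ \frac{99\gamma}{p}\,\Phi. \tag{8}$$

**The total cost.** Distribute $\Phi$ by charging $(3/4)^{i^*}x(v)$ to each vertex $v\in B_{i^*}$.

Consider a charged vertex $v$. If $v\in S$, it lies in no later region and is never charged again. Otherwise $v$ belongs to a child region $R'$. The set $K_{i^*}(R)$ has exactly $8^{i^*}p^2$ vertices, all of which precede $v$. By the choice of $S_2$, at most half of them lie in $R'$. So the rank of $v$ drops by at least $8^{i^*}p^2/2$.

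The regions containing $v$ are nested, so its rank never increases. Block $i$ spans $7\cdot8^ip^2$ ranks, and hence $v$ is charged with index $i$ at most $14$ times. Its total charge is at most
$$14\,x(v)\sum_{i\ge0}(3/4)^i=56\,x(v).$$
Summing (8) over all nodes gives
$$\sum_{v\in V}x(v)\lambda(v)\ \le\ \frac{99\gamma}{p}\cdot56\,x(V)\ =\ \frac{x(V)}a.\qquad∎$$

This completes the proofs of Theorems 3.2 and 1.1.

## 6 Subgraph Isomorphism

We may assume that $k$ exceeds a suitable constant. We may also assume that $H$ is $K_h$-minor-free: this can be tested in polynomial time [23], and otherwise the answer is no. For $\ell\le k$, put
$$\eta(\ell)=\ell/\log k+k^{4/5}.$$

Let $X\subseteq V(H)$. Two components $C,C'$ of $H-X$ are *equivalent* if some isomorphism from $H[X\cup C]$ to $H[X\cup C']$ fixes $X$ pointwise. The next lemma follows the counting argument of Bodlaender, Nederlof and van der Zanden [7].

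**Lemma 6.1.** *Let $|X|=O(\sqrt k)$, and let $Q$ be a union of components of $H-X$ with $|Q|\le\ell$. In time $2^{O(\eta(\ell))}$ and polynomial space, one can sort these components into groups of equivalent ones such that the following holds. There are $2^{O(\eta(\ell))}$ ways to choose how many components of each group go to each of three parts.*

*Proof.* We use three known facts about $K_h$-minor-free graphs.

- Such a graph has at most $d$ times as many edges as vertices, for a constant $d$.
- In such a graph, the vertices outside a set $X$ have $O(|X|+1)$ distinct neighbourhoods in $X$ [14].
- There are $2^{O(m)}$ such graphs on $m$ vertices, up to isomorphism [2].

Contract each component to a vertex. By the first fact, at most $|X|$ components have $2d$ or more neighbours in $X$. For a small constant $\varepsilon>0$, at most $\ell/(\varepsilon\log k)$ components have more than $\varepsilon\log k$ vertices. Each component of these two kinds forms its own group.

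By the second fact, the remaining components have $O(\sqrt k)$ distinct neighbourhoods. Each of these has fewer than $2d$ vertices. For a fixed neighbourhood, the third fact leaves $2^{O(m)}\cdot2^{2dm}$ equivalence classes of components with $m$ vertices. If $\varepsilon$ is small enough, there are $O(k^{3/4})$ classes in total. We use them as groups, testing equivalence by brute force.

The number of ways is at most $3^{|X|+\ell/(\varepsilon\log k)}\cdot(k+1)^{O(k^{3/4})}=2^{O(\eta(\ell))}$. ∎

*Proof of Theorem 1.2.* A subproblem consists of a set $R\subseteq V$, a set $X\subseteq V(H)$, an injection $\varphi\colon X\to V\setminus R$, and a union $Q$ of components of $H-X$. It asks for an injection $Q\to R$ that, together with $\varphi$, preserves all edges incident with $Q$. Initially $R=V$, $X=\emptyset$ and $Q=V(H)$.

Let $\ell=|Q|$, and assume $1\le\ell\le|R|$, since otherwise the answer is immediate. We use the decompositions of Lemma 4.1. Exchanging equivalent components never changes the answer.

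*The case $\eta(\ell)>\log n$.* Enumerate the following data:

- an index $j$, a node $t$ of $\mathcal T_j$, and a $j$-light set $T\subseteq\beta(t)$;
- a set $Y\subseteq Q$ and a bijection $\psi\colon Y\to T$ that, together with $\varphi$, preserves the edges from $Y$ to $X\cup Y$;
- using Lemma 6.1 for $X\cup Y$, a distribution of the components of $H[Q\setminus Y]$ into parts $Q_1,Q_2,Q_3$, each with at most $\ell/2$ vertices.

Accept if, for some choice, the three parts can be embedded into $I_{t_1}$, $I_{t_2}$ and $O_t$, respectively. We test this recursively, with $X\cup Y$ and $\varphi\cup\psi$ in place of $X$ and $\varphi$.

Acceptance yields an embedding, because the three regions are disjoint and no edge of $H$ joins different parts. Conversely, suppose an embedding with image $P$ exists. Take $j=j(P)$, let $t$ be the centre of the indicator function of $P$, and let $T=P\cap\beta(t)$. Each component of $H[Q\setminus Y]$ is mapped into one of the three regions, so this choice is accepted.

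Along any branch, $\ell$ halves and $X$ grows by $O(\sqrt\ell)$ at each step. So $|X|=O(\sqrt k)$ throughout. The number of choices is
$$n^{O(1)}\cdot(2\ell)^{O(\sqrt\ell)}\cdot2^{O(\eta(\ell))}=2^{O(\eta(\ell))}.$$

*The case $\eta(\ell)\le\log n$.* For each $j$, run a dynamic program on $\mathcal T_j$. A state consists of

- a node $t$;
- a bijection $\psi$ from a set $Y\subseteq Q$ onto a light subset of $A_t$;
- a union $Q'$ of components of $H[Q\setminus Y]$, recorded only by the number of components it takes from each group.

The state is true if $Q'$ embeds into $I_t$, consistently with $\varphi\cup\psi$, so that its image together with $\psi(Y)$ has a light intersection with every bag in the subtree of $t$.

To evaluate a state, pick a representative $Q'$. Enumerate the sets $Y'\subseteq Q'$ and the injections of $Y'$ into $\beta(t)\setminus A_t$ for which the image of $Y\cup Y'$ is light and the edges from $Y'$ to $X\cup Y\cup Y'$ are preserved. Then use Lemma 6.1 to enumerate the distributions of the components of $H[Q'\setminus Y']$ between the two children.

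Discard a distribution if the part given to $t_i$ has a neighbour in $Y\cup Y'$ that is mapped outside $A_{t_i}$. Otherwise that part, together with the vertices of $Y\cup Y'$ mapped into $A_{t_i}$, defines a state of $t_i$. A missing child must receive the empty part. The state of $t$ is true exactly when some choice makes the states of its children true.

There are $2^{O(\eta(\ell))}n^{O(1)}=n^{O(1)}$ states and transitions. By Lemma 4.1(b), an embedding exists exactly when, for some $j$, the root state with $Y=\emptyset$ and $Q'=Q$ is true.

*Complexity.* The recursion has depth at most $1+\log k$, so the space is polynomial. The logarithm of the number of calls is
$$O\Big(\sum_{0\le i\le\log k}\eta(k/2^i)\Big)=O\big(k/\log k+k^{4/5}\log k\big)=O(k/\log k).\qquad∎$$

## 7 Conclusion and Further Research

We have shown that the basic $k$-vertex pattern problems on minor-free graphs can be solved, and their solutions counted, in time $2^{O(\sqrt k)}n^{O(1)}$ and polynomial space. We close with three questions.

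**Large weights.** We encode weights in exponents, so Theorem 1.1 needs them to be polynomially bounded. Can a shortest directed path on $k$ vertices be found within the same bounds when the weights are given in binary?

**Distance constraints.** The framework of [17] also handles constraints on the distances between pattern vertices, on $K_{3,h}$-minor-free graphs. It would be interesting to obtain such results in polynomial space.

**The polynomial factor.** We made no attempt to optimize the dependence on $n$, and the weighted planar algorithms of [5] suggest that it can be much smaller. Is time $2^{O(\sqrt k)}\cdot n$ possible in polynomial space?

## References

1. N. Alon, P. Seymour, R. Thomas. A separator theorem for nonplanar graphs. *J. Amer. Math. Soc.*, 1990.
2. O. Amini, F. V. Fomin, S. Saurabh. Counting subgraphs via homomorphisms. *SIAM J. Discrete Math.*, 2012.
3. S. Arora, E. Hazan, S. Kale. The multiplicative weights update method: a meta-algorithm and applications. *Theory of Computing*, 2012.
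4. P. Biswal, J. R. Lee, S. Rao. Eigenvalue bounds, spectral partitioning, and metrical deformations via flows. *J. ACM*, 2010.
5. M. Bentert, F. V. Fomin, P. A. Golovach. A framework for parameterized subexponential-subcubic-time algorithms for weighted problems in planar graphs. arXiv:2604.00891, 2026.
6. H. L. Bodlaender, M. Cygan, S. Kratsch, J. Nederlof. Deterministic single exponential time algorithms for connectivity problems parameterized by treewidth. *Inf. Comput.*, 2015.
7. H. L. Bodlaender, J. Nederlof, T. C. van der Zanden. Subexponential time algorithms for embedding $H$-minor free graphs. ICALP 2016.
8. E. D. Demaine, F. V. Fomin, M. Hajiaghayi, D. M. Thilikos. Subexponential parameterized algorithms on bounded-genus graphs and $H$-minor-free graphs. *J. ACM*, 2005.
9. M. DeVos, G. Ding, B. Oporowski, D. P. Sanders, B. Reed, P. Seymour, D. Vertigan. Excluding any graph as a minor allows a low tree-width 2-coloring. *J. Combin. Theory Ser. B*, 2004.
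10. H. Djidjev. Partitioning planar graphs with vertex costs: algorithms and applications. *Algorithmica*, 2000.
11. F. Dorn, F. V. Fomin, D. Lokshtanov, V. Raman, S. Saurabh. Beyond bidimensionality: parameterized subexponential algorithms on directed graphs. STACS 2010.
12. F. V. Fomin, D. Lokshtanov, D. Marx, M. Pilipczuk, M. Pilipczuk, S. Saurabh. Subexponential parameterized algorithms for planar and apex-minor-free graphs via low treewidth pattern covering. FOCS 2016.
13. F. V. Fomin, P. Kaski, D. Lokshtanov, F. Panolan, S. Saurabh. Parameterized single-exponential time polynomial space algorithm for Steiner Tree. ICALP 2015.
14. J. Gajarský, P. Hliněný, J. Obdržálek, S. Ordyniak, F. Reidl, P. Rossmanith, F. Sánchez Villaamil, S. Sikdar. Kernelization using structural parameters on sparse graph classes. *J. Comput. Syst. Sci.*, 2017.
15. D. Lokshtanov, M. Mnich, S. Saurabh. Planar $k$-Path in subexponential time and polynomial space. WG 2011.
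16. D. Lokshtanov, J. Nederlof. Saving space by algebraization. STOC 2010.
17. D. Marx, M. Pilipczuk, M. Pilipczuk. Pattern-sparse tree decompositions in $H$-minor-free graphs. arXiv:2603.29825, 2026.
18. H. Molter. Running-time lower bounds under FPT $\ne$ W[1]. arXiv:2611.26080, 2026.
19. J. Nederlof. Detecting and counting small patterns in planar graphs in subexponential parameterized time. STOC 2020.
20. J. Nederlof, M. Pilipczuk, C. M. F. Swennenhuis, K. Węgrzycki. Hamiltonian cycle parameterized by treedepth in single exponential time and polynomial space. arXiv:2002.04368, 2020.
21. G. Parisi, N. Sourlas. Self avoiding walk and supersymmetry. *J. Physique Lettres*, 1980.
22. M. Pilipczuk, S. Siebertz. Polynomial bounds for centered colorings on proper minor-closed graph classes. SODA 2019.
23. N. Robertson, P. D. Seymour. Graph minors XIII: the disjoint paths problem. *J. Combin. Theory Ser. B*, 1995.
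24. S. Tazari. Faster approximation schemes and parameterized algorithms on $H$-minor-free and odd-minor-free graphs. MFCS 2010.
25. M. Włodarczyk. Clifford algebras meet tree decompositions. *Algorithmica*, 2019.

## Appendix A. Separators with costs

We prove Lemma 2.1 by following [1], with vertex costs as lengths. Vertex lengths normalized in $\ell_2$ are also used in [4].

Call a set *heavy* if its weight exceeds $w(V)/2$. If $G$ has no heavy component, return $\emptyset$. Otherwise we maintain a heavy connected set $C$ and sets $B_1,\dots,B_m$ with the following properties:

- the sets $C,B_1,\dots,B_m$ are disjoint, connected and pairwise adjacent;
- $N(C)\subseteq B_1\cup\dots\cup B_m$;
- $c(B_i\cap N(C))\le h\rho$ for every $i$.

Initially $C$ is the heavy component and $m=0$. Since $G$ is $K_h$-minor-free, we always have $m\le h-2$.

Suppose we find $X\subseteq C$ with $c(X)\le h\rho$ such that $G[C\setminus X]$ has no heavy component. Then we return $N(C)\cup X$. This set has cost at most $h^2\rho$, and the components outside $C$ are not heavy because $C$ is. We show how to find such an $X$ or shrink $C$.

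Let $A_i=N(B_i)\cap C$. For $v\in C$, let $d_i(v)$ be the least cost of a path in $G[C]$ from $A_i$ to $v$, counting both ends. For $\tau\in(0,\rho]$, put
$$Z_i(\tau)=\{v\in C\colon\ d_i(v)-c(v)<\tau\le d_i(v)\}.$$
Then $\int_0^\rho c(Z_i(\tau))\,d\tau\le\sum_vc(v)^2\le\rho^2$. So some $\tau_i$ satisfies $c(Z_i(\tau_i))\le\rho$. We find it by trying $\rho$ and the endpoints of the intervals above.

Every vertex of $A_i\setminus Z_i(\tau_i)$ has $d_i<\tau_i$. This inequality propagates along the edges of $G[C\setminus Z_i(\tau_i)]$.

Let $Z=\bigcup_iZ_i(\tau_i)$, so that $c(Z)\le h\rho$. If $G[C\setminus Z]$ has no heavy component, we are done. Otherwise let $C'$ be its heavy component.

*Case 1: $C'$ meets every $A_i$.* Pick $v\in C'$. Then $d_i(v)<\rho$ for all $i$. Let $X$ consist of $v$ and cheapest paths in $G[C]$ from $v$ to the sets $A_i$. The set $X$ is connected and adjacent to every $B_i$, and $c(X)\le h\rho$.

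If $G[C\setminus X]$ has no heavy component, we are done. Otherwise we replace $C$ by that component, add $X$ as a new set $B_{m+1}$, and discard the sets that are no longer adjacent to $C$.

*Case 2: $C'$ misses some $A_i$.* Let $B_i'$ be the component of $G[B_i\cup(C\setminus C')]$ that contains $B_i$. It contains the nonempty set $A_i$. Let $C''$ be the component of $G[C\setminus B'_i]$ that contains $C'$.

A vertex of $B'_i$ has no neighbour in $C''\setminus C'$, since such a neighbour would itself belong to $B'_i$. So every vertex of $B'_i\cap N(C'')$ has a neighbour in $C'$. It cannot lie in $B_i$, because $C'$ misses $A_i$, and hence it lies in $Z$. Thus $c(B'_i\cap N(C''))\le h\rho$. We replace $C$ by $C''$ and $B_i$ by $B'_i$, and discard the sets that are no longer adjacent to $C$.

In both cases the properties are preserved and $C$ shrinks. So the procedure stops after at most $n$ rounds. ∎
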